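\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Rationally connected varieties fibred in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a rationally connected variety or a Calabi--Yau manifold is fibred in abelian varieties, then its dimension is bounded in terms of the dimension of the base.
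\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{rational abelian fibration} on a complex projective manifold $X$ is a dominant rational map $X\dashrightarrow B$ whose general fibre is birational to an abelian variety. A pencil of plane cubics and an elliptic K3 surface are the first examples. If $X$ is rationally connected or a Calabi--Yau manifold, then the fibres have to degenerate, since their $1$-forms do not extend to $X$. On the other hand, every degeneration contributes positively to $K_X$. This suggests the following.

\begin{que}\label{que}
Let $X\dashrightarrow B$ be a rational abelian fibration on a rationally connected manifold or on a Calabi--Yau manifold. Is $\dim X$ bounded in terms of $\dim B$?
\end{que}

For Calabi--Yau manifolds, bounds of this kind were obtained under assumptions on the singular fibres. Oguiso \cite{Ogu97} studied moderate abelian fibrations over $\PP^1$. Zhang and Zuo \cite{ZZ05} treated semistable fibrations, with a bound depending on the base variety. To our knowledge, the question was open in general even for $B=\PP^1$. It cannot be reduced to the semistable case, because a base change destroys the assumption on $X$.

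In this paper we answer Question \ref{que} affirmatively.

\begin{thm}\label{main}
For every $b$ there is an integer $g(b)$ with the following property. Let $X$ be a projective manifold which is either
\begin{enumerate}[(a)]
\item rationally connected, or
\item simply connected with $K_X\sim0$.
\end{enumerate}
If $X\dashrightarrow B$ is a rational abelian fibration with $\dim B=b$, then its general fibre has dimension at most $g(b)$.
\end{thm}

Nothing is assumed about the singular fibres, the polarisation or the existence of a section. In particular, for large $n$ there is no pencil of hypersurfaces in $\PP^n$, of any degree, whose general member is birational to an abelian variety. The proof does not give an explicit value of $g(b)$. Necessarily $g(b)\geq5b$, see Remark \ref{rem:examples}.

The theorem is a special case of a result in which $X$ enters only through its fundamental group and the following stability property of its cotangent bundle, cf.\ \cite{CP11}:
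\begin{equation}\tag{S}\label{S}
\begin{gathered}
\text{for every $r\geq1$, every pseudoeffective invertible}\\
\text{subsheaf of $\Omega^r_X$ is numerically trivial.}
\end{gathered}
\end{equation}
We denote by $\tilde q(X)$ the supremum of the irregularities of the finite \'etale covers of $X$.

\begin{thm}\label{general}
For every $b$ there is an integer $g(b)$ with the following property. Let $X$ be a projective manifold which satisfies \eqref{S} and has virtually abelian fundamental group. Let $\cA\to B$ be an abelian scheme of relative dimension $g$ over a variety of dimension $b$. If there is a dominant rational map $X\dashrightarrow\cA$, then
$$g\leq g(b)+\tilde q(X).$$
\end{thm}

This applies, for instance, whenever $-K_X$ is nef, see Lemma \ref{lem:S}.

Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} proved that irreducible Calabi--Yau varieties of fixed dimension with an abelian fibration are birationally bounded. By Theorem \ref{main}, in the smooth case it is enough to fix the dimension of the base.

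\begin{cor}
Fix $b$. The simply connected irreducible Calabi--Yau manifolds admitting a morphism onto a $b$-dimensional variety, whose general fibre is an abelian variety of positive dimension, are birationally bounded.
\end{cor}

The proof of Theorem \ref{general} shows that, up to a summand of bounded rank, the monodromy of $\cA$ is finite along larger and larger subvarieties of $B$. Suppose that it is finite along the fibres of $B\dashrightarrow Y$. In Section \ref{sec:forms} we construct a twisted differential form on $X$, and deduce from \eqref{S} that $K_Y+\Theta$ is not pseudoeffective for a boundary $\Theta$ which records the local monodromies. The use of ages there follows the work of Koll\'ar and Larsen \cite{KL09} on quotients of abelian varieties. In Section \ref{sec:fano}, the Minimal Model Program gives a fibration of $Y$ along whose fibres the monodromy is controlled. The induction is carried out in Section \ref{sec:proof}.

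\section{Preliminaries}

We work over $\mathbb C$ and use the terminology of \cite{KM98}. A \emph{fibration} is a dominant rational map with irreducible general fibre. After passing to suitable dense open subsets of the source and the target, a fibration is a smooth morphism and a topological fibre bundle. We do this without further comment. Thus the fundamental group of a general fibre maps onto a normal subgroup of the fundamental group of the source.

For a prime divisor $D$, we denote by $\mu_D$ a small loop around a general point of $D$. A boundary $\Delta=\sum(1-1/k_D)D$ on a normal variety $F$ is \emph{standard} if $k_D\in\{1,2,\dots,\infty\}$ for all $D$. In this case $\pi_1(F,\Delta)$ is the quotient of $\pi_1(F_{\rm reg}\setminus\Supp\Delta)$ by the normal subgroup generated by the $\mu_D^{k_D}$ with $k_D<\infty$.

Besides the existence of Mori fibre spaces and of extractions \cite[Corollaries 1.3.3 and 1.4.3]{BCHM}, we need the following results.

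\begin{thm}\label{thm:known}
Fix a positive integer $b$.
\begin{enumerate}[(1)]
\item \cite{Bir21} For each $\varepsilon>0$, the $\varepsilon$-lc Fano varieties of dimension at most $b$ form a bounded family.
\item \cite[Theorems 1.1 and 1.5]{HMX14} Consider lc pairs of dimension at most $b$ with coefficients in a fixed DCC set. The log canonical thresholds of reduced $\Q$-Cartier divisors with respect to these pairs satisfy the ACC. Only finitely many coefficients occur in those pairs which are projective and have numerically trivial log canonical class.
\item \cite{Bra21,BFMS22} Let $(F,\Delta)$ be a projective klt pair of dimension at most $b$, with $\Delta$ standard and $-(K_F+\Delta)$ ample. Then $\pi_1(F,\Delta)$ is finite. It has a normal abelian subgroup of rank at most $b$ whose index is bounded in terms of $b$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:S}
Let $X$ be a projective manifold. If $X$ is rationally connected or if $-K_X$ is nef, then $X$ satisfies \eqref{S} and $\pi_1(X)$ is virtually abelian.
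\end{lem}

\begin{proof}
If $X$ is rationally connected, then it is simply connected, and an invertible subsheaf of $\Omega_X^r$ has negative degree on a general very free curve \cite{Kol96}. If $-K_X$ is nef, then $\pi_1(X)$ is virtually abelian \cite{Pau97,CH19}. Moreover, the Harder--Narasimhan slopes of $T_X$ with respect to any polarisation are non-negative \cite[Theorem 1.2]{Cao13}. Hence an invertible subsheaf of $\Omega_X^r$ has non-positive degree, and it is numerically trivial if it is pseudoeffective.
\end{proof}

\begin{rem}\label{rem:hodge}
Let $\cA$ be a polarised abelian scheme over a smooth variety, let $V$ be the first rational cohomology group of a fibre, and let $\Gamma\subseteq GL(V)$ be the monodromy group. By \cite[\S4]{Del71}, the representation $V$ is semisimple, and so is the identity component of the Zariski closure of $\Gamma$. In particular, $\Gamma$ is finite if it is virtually abelian. If $\Gamma$ is finite, then $\cA$ is constant on a finite \'etale cover.

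We call a subspace $W\subseteq V$ \emph{admissible} if it is the fixed space of a normal subgroup of $\Gamma$. Such a subspace is a sum of isotypic components, hence the image of a central idempotent of $\operatorname{End}_\Gamma V$. By the theorem of the fixed part, the circle defining the Hodge structure acts on this algebra, and being connected it fixes the central idempotents. Therefore $W$ is a sub-variation of Hodge structure, and it corresponds to a quotient $\cA\to\cA_W$.
\end{rem}

We finish the section with a lemma on finite groups. For an automorphism $s$ of a finite dimensional $\Q$-vector space, set
$$\rho(s)=\rk(s-1).$$
This is invariant under conjugation and inversion, and $\rho(ss')\leq\rho(s)+\rho(s')$. If $s$ has finite order, then the order is bounded in terms of $\rho(s)$.

\begin{dfn}
A finite normal subgroup $Q$ of a group $\Gamma$ is \emph{$l$-bounded} if there is a series $Q=Q_0\supseteq\dots\supseteq Q_l=1$ of normal subgroups of $\Gamma$, in which each quotient either has order at most $l$, or is abelian and generated by $l$ elements.
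\end{dfn}

This property passes to quotients of $\Gamma$. The order of an $l$-bounded group is bounded in terms of $l$ and its exponent.

\begin{lem}\label{lem:clean}
Let $W$ be a finite dimensional $\Q$-vector space, let $Q$ be an $l$-bounded subgroup of $\Gamma\subseteq GL(W)$, and let $R>0$. Then there is a normal subgroup of $\Gamma$ whose fixed space $W'$ satisfies the following:
\begin{enumerate}[(i)]
\item $\dim W/W'$ is bounded in terms of $l$ and $R$;
\item every $s\neq1$ in the image of $Q$ in $GL(W')$ has $\rho(s)>R$.
\end{enumerate}
\end{lem}

\begin{proof}
All bounds below depend only on $l$ and $R$. Suppose that $1\neq s\in Q$ has $\rho(s)\leq R$, and let $s\in Q_i\setminus Q_{i+1}$. The order of $s$ is bounded, so its $\Gamma$-conjugates lie in boundedly many cosets of $Q_{i+1}$. If two distinct conjugates lie in the same coset, we replace $s$ by their quotient. This element lies in $Q_{i+1}$ and has $\rho\leq2R$. After at most $l$ such steps we reach an element $s\neq1$ of $Q$ with $\rho(s)\leq2^lR$ and with boundedly many $\Gamma$-conjugates. Their common fixed space $W_1\subsetneq W$ has bounded codimension.

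We repeat the argument on $W_1$ and continue until (ii) holds. This gives a chain $W=W_0\supsetneq\dots\supsetneq W_t=W'$ of fixed spaces of normal subgroups, with $\dim W_j/W_{j+1}$ bounded. It also gives elements $s_j\in Q$ which act trivially on $W_{j+1}$ but not on $W_j$.

It remains to bound $t$. The image of $Q$ in each $GL(W_j/W_{j+1})$ has bounded order. By complete reducibility, the image $\overline Q$ of $Q$ in $GL(W/W')$ has bounded exponent, hence bounded order. The elements $s_j$ show that the kernels of the actions of $\overline Q$ on the spaces $W_j/W'$ increase strictly with $j$. Thus $2^t\leq|\overline Q|$.
\end{proof}

\section{Twisted differential forms}\label{sec:forms}

In this section $X$ is a projective manifold, $\cA\to B$ is a polarised abelian scheme of relative dimension $w\geq1$, and $\sigma\colon X\dashrightarrow\cA$ is a dominant map such that $X\dashrightarrow B$ is a fibration. We view $\sigma$ as a section of the pullback of $\cA$ to an open subset $X^\circ\subseteq X$. Let $\cE$ be the Hodge bundle of this pullback, and let $\Gamma$ be the monodromy group.

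Let $E\subseteq X$ be a prime divisor with local equation $x$ at a general point. Let $T_E\in\Gamma$ be the monodromy along $\mu_E$, let $S_E$ be its semisimple part, and let $m_E$ be the order of $S_E$. Set
$$\rho_E=\rho(T_E)\quad\text{and}\quad r_E=\rho(T_E^{m_E}).$$
On the cover $x=z^{m_E}$ the abelian scheme extends to a semiabelian scheme. Choose a frame $e_1,\dots,e_w$ of its bundle of invariant $1$-forms which consists of eigenvectors for the covering group. There are unique $\alpha_i\in[0,1)$ such that the $x^{-\alpha_i}e_i$ are single valued, and the eigenvalues of $S_E$ are the numbers $\exp(\pm2\pi\sqrt{-1}\alpha_i)$. Set
$$a_E=\alpha_1+\dots+\alpha_w.$$
For $M$ sufficiently divisible, the generators $(e_1\wedge\dots\wedge e_w)^{\otimes M}$ extend $(\det\cE)^{\otimes M}$ in codimension one, and hence to a line bundle on $X$. We denote its class by $M\lambda$.

The first lemma is a form of the height inequality of de Jong and Shokrieh \cite{dJS22}. We include a proof by averaging theta constants.

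\begin{lem}\label{lem:theta}
The class $\lambda-\sum_E\frac{r_E}{60m_E}E$ is pseudoeffective.
\end{lem}

\begin{proof}
Replacing $\cA$ by $(\cA\times\cA^\vee)^4$ multiplies $\lambda$ and all $r_E$ by $8$, and does not change $m_E$. By Zarhin's trick we may thus assume that $\cA$ is principally polarised.

Let $n$ be even, and consider the theta constants $\theta[u,v]$ with characteristics in $(\frac1n\Z/\Z)^{2w}$. For $M$ sufficiently divisible, their $M$-th powers are permuted by $Sp_{2w}(\Z)$, acting in weight $M/2$. Let $J_n$ be the set of characteristics for which $\theta[u,v]$ does not vanish identically on the universal cover of $X^\circ$. This set is invariant under monodromy. Moreover $|J_n|/n^{2w}\to1$, since torsion points equidistribute on a fibre and the theta divisor is closed of measure zero. The product $\prod_{J_n}\theta[u,v]^M$ is a non-zero section of $(\det\cE)^{\otimes M|J_n|/2}$.

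Fix $E$ and write $r=r_E$. In a suitable symplectic basis, the period matrix on the cover $x=z^{m_E}$ is the sum of a holomorphic matrix and of
$$\frac{\log z}{2\pi\sqrt{-1}}\begin{pmatrix}q&0\\0&0\end{pmatrix},$$
where $q$ is a positive definite integral quadratic form in $r$ variables. For $u\in\R^w$, let $u'\in\R^r$ consist of the first $r$ coordinates, and put $h(u')=\min_{\nu\in\Z^r}q(\nu+u')$. The theta series gives
$$\theta[u,v]=O\big(|z|^{h(u')/2}\big).$$
Therefore $\lambda$ is $\Q$-linearly equivalent to an effective divisor whose multiplicity along each $E$ is at least
$$\frac1{m_E|J_n|}\sum_{(u,v)\in J_n}h(u').$$
As $n\to\infty$, this tends to $I/m_E$, where $I$ is the mean value of $q$ on the Voronoi cell of $\Z^r$. In the metric $q$ the cell has volume $\sqrt{\det q}\geq1$. So, for $r\geq1$, the number $I$ is at least the mean value of the squared norm on the ball of volume $1$ centred at the origin. The unit ball has volume at most $(2\pi e/r)^{r/2}$, hence
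$$I\geq\frac r{r+2}\cdot\frac r{2\pi e}\geq\frac r{60}.$$
The lemma follows by passing to the limit.
\end{proof}

\begin{lem}\label{lem:age}
We have $a_E\geq\rho(S_E)/26$. There is an absolute rational constant $c\in(0,\frac12)$ such that
$$a_E+\frac{r_E}{60m_E}\geq\min\{1,2c\rho_E\}.$$
\end{lem}

\begin{proof}
For $d\geq2$, the sum of the primitive $d$-th roots of unity is at most half their number. Since $S_E$ is rational, we get
$$\tfrac12\rho(S_E)\leq\tr(1-S_E)=\sum2(1-\cos2\pi\alpha_i)\leq4\pi a_E.$$
This gives the first claim. For the second we may assume that $a_E<1$. Then $\rho(S_E)<26$, so $m_E$ is at most an absolute constant $m_0$. As $\rho_E\leq\rho(S_E)+r_E$, we can take $c=1/(120m_0)$.
\end{proof}

We fix this constant $c$ for the rest of the paper.

Now let $B\dashrightarrow Y$ be a fibration to a projective manifold, and let $p\colon X\dashrightarrow Y$ be the composite map. After blowing up $Y$, we may assume that every prime divisor $E\subseteq X$ either dominates $Y$ or dominates a prime divisor $D\subseteq Y$. We call $E$ \emph{horizontal} in the first case and \emph{vertical} in the second. For vertical $E$, let $k_E$ be its multiplicity in $p^*D$. We may also assume that $X^\circ$ is a fibre bundle over an open set $Y^\circ\subseteq Y$ whose complement is a simple normal crossing divisor. Let $Q\subseteq\Gamma$ be the monodromy group of a general fibre of $p$. Then the monodromy induces a homomorphism
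$$\chi\colon\pi_1(Y^\circ)\to\Gamma/Q.$$

\begin{lem}\label{lem:form}
Assume that $Q$ is finite. Then there is an invertible subsheaf $L\subseteq\Omega_X^{\dim Y+w}$ such that
$$L\sim_\Q p^*K_Y+\lambda+\sum o_EE,$$
where $o_E\geq k_E-1+a_E$ if $E$ is vertical, $o_E\geq a_E-1$ if $E$ is horizontal, and $o_E\geq0$ if $T_E=1$.
\end{lem}

\begin{proof}
By Remark \ref{rem:hodge}, the abelian scheme is locally constant along the fibres of $p$. Thus, locally on $X^\circ$ in the analytic topology, it is the pullback of a family $\cG$ over an open subset of $Y^\circ$. The section $\sigma$ gives a map to $\cG$, which is generically a submersion because $\sigma$ is dominant. Pulling back forms of top degree on $\cG$ gives a non-zero map
$$p^*K_Y\otimes\det\cE\to\Omega^{\dim Y+w}_{X^\circ},$$
which does not depend on the local choices. We show that it is meromorphic along every $E$ and estimate its order $o_E$. The sheaf $L$ is then the saturation of its image.

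Work on a small polydisc around a general point of $E$ and on its cover $x=z^{m_E}$. Replacing $\sigma$ by a multiple only rescales our map. By the N\'eron mapping property, we may therefore assume that $\sigma$ extends to a section of the semiabelian scheme on the cover.

If $E$ is vertical, choose coordinates with $p(x,y,y')=(x^{k_E},y)$. The semiabelian scheme is determined by the variation of Hodge structure, so it is the pullback of a family $\cG$ over the polydisc with coordinates $(z,y)$. If $E$ is horizontal, choose coordinates with $p(x,y,y')=y$. Then $T_E\in Q$ has finite order, and the semiabelian scheme is the pullback of a family $\cG$ of abelian varieties over the polydisc with coordinates $y$.

In both cases the covering group acts on the manifold $\cG$, and $\sigma$ gives an equivariant map to $\cG$. The image of the origin is a fixed point. Near this point, choose fibre coordinates $u_1,\dots,u_w$ on $\cG$ which are eigenfunctions with the same characters as $e_1,\dots,e_w$. By equivariance,
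$$\sigma^*u_i=x^{\alpha_i}h_i$$
with $h_i$ holomorphic in $(x,y,y')$. If $\tau$ is a local generator of $K_Y$, then up to a unit the image of $\tau\otimes(e_1\wedge\dots\wedge e_w)$ is
$$p^*\tau\wedge\bigwedge_id(x^{\alpha_i}h_i)=x^{a_E}\,p^*\tau\wedge\bigwedge_i\Big(dh_i+\alpha_ih_i\frac{dx}x\Big).$$
If $E$ is vertical, then $p^*\tau$ is a unit multiple of $x^{k_E-1}dx\wedge dy$, so the terms with $dx/x$ disappear. If $E$ is horizontal, they produce at most a simple pole. If $T_E=1$, then all $\alpha_i$ vanish. This gives the three estimates.
\end{proof}

\begin{dfn}\label{dfn:adapted}
Let $Y^\circ$ be the complement of a simple normal crossing divisor in a projective manifold $Y$, let $\chi\colon\pi_1(Y^\circ)\to H$ be a homomorphism, and let $\varepsilon\in(0,\frac12)$ be rational. Let $\Theta=\sum\theta_DD$ be a $\Q$-divisor supported on $Y\setminus Y^\circ$ with $0\leq\theta_D<1$. We say that $\Theta$ is \emph{$\varepsilon$-adapted} to $\chi$ if, for every component $D$ of $Y\setminus Y^\circ$ with $\theta_D\leq1-\varepsilon$, we are given integers $k_D\geq1$ and $\rho_D\geq0$ such that
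$$\theta_D=1-\frac{1-c\rho_D}{k_D},$$
and such that $\chi(\mu_D)^{k_D}=1$ if $\rho_D=0$. The conjugates of the elements $\chi(\mu_D)^{k_D}$, for $\theta_D\leq1-\varepsilon$, are called the \emph{distinguished} elements of $H$.
\end{dfn}

Note that these integers satisfy $k_D\leq1/\varepsilon$ and $\rho_D<1/c$. The following is the main result of this section.

\begin{pro}\label{pro:notpsef}
Assume that $X$ satisfies \eqref{S}, that $Q$ is finite with $\rho(s)>26$ for all $1\neq s\in Q$, and that $T_E\neq1$ for some prime divisor $E\subseteq X$. Then for every rational $\varepsilon\in(0,\frac12)$ there is a divisor $\Theta$ on $Y$, $\varepsilon$-adapted to $\chi$, such that:
\begin{enumerate}[(i)]
\item $K_Y+\Theta$ is not pseudoeffective, and in particular $\dim Y>0$;
\item every distinguished element of $\Gamma/Q$ is the class of some $s\in\Gamma$ with $\rho(s)<1/c$.
\end{enumerate}
\end{pro}

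\begin{proof}
For a component $D$ of $Y\setminus Y^\circ$, let $\theta_D$ be the minimum of $1-\varepsilon/2$ and of the numbers $1-(1-c\rho_E)/k_E$, where $E$ runs through the prime divisors of $X$ dominating $D$. If $\theta_D\leq1-\varepsilon$, then the minimum is attained by some $E$, and we set $k_D=k_E$ and $\rho_D=\rho_E$. The class of $T_E$ in $\Gamma/Q$ is conjugate to $\chi(\mu_D)^{k_E}$. Hence $\Theta=\sum\theta_DD$ is $\varepsilon$-adapted and (ii) holds.

For every vertical $E$ we have
$$\operatorname{mult}_Ep^*\Theta\leq k_E-1+\min\{1,2c\rho_E\},$$
and the inequality is strict if $T_E\neq1$. If $E$ is horizontal and $T_E\neq1$, then $T_E=S_E\in Q$, so $a_E>1$ by Lemma \ref{lem:age}. Lemmas \ref{lem:theta}, \ref{lem:age} and \ref{lem:form} therefore give
$$L\sim_\Q p^*(K_Y+\Theta)+P+\sum d_EE,$$
where $P$ is pseudoeffective, $d_E\geq0$ for all $E$, and $d_E>0$ whenever $T_E\neq1$. If $K_Y+\Theta$ were pseudoeffective, then $L$ would be pseudoeffective and not numerically trivial. This contradicts \eqref{S}.
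\end{proof}

\section{Fundamental groups of fibres}\label{sec:fano}

The goal of this section is the following result, which does not involve abelian varieties.

\begin{pro}\label{pro:fibres}
For every $b$ there are a rational number $\varepsilon\in(0,\frac12)$ and an integer $N$ with the following property. In the notation of Definition \ref{dfn:adapted}, assume that $\dim Y\leq b$, that $\Theta$ is $\varepsilon$-adapted to $\chi$, and that $K_Y+\Theta$ is not pseudoeffective. Then there is a fibration $Y\dashrightarrow Z$ with $\dim Z<\dim Y$ such that the image $H_0\subseteq H$ of the fundamental group of a general fibre satisfies one of the following:
\begin{enumerate}[(i)]
\item every finite quotient of $H_0$ has a normal abelian subgroup of rank and index at most $N$;
\item $H_0$ has a subgroup of index at most $N$ generated by at most $N$ distinguished elements.
\end{enumerate}
\end{pro}

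In (ii) it is essential that the subgroup is generated, and not only normally generated, by these elements. We need two lemmas.

\begin{lem}\label{lem:plt}
Let $(F,\Delta)$ be a projective plt pair with $\Delta$ standard and $-(K_F+\Delta)$ ample. Assume that $S=\lfloor\Delta\rfloor$ is either zero or an ample $\Q$-Cartier prime divisor. Then $\pi_1(F,\Delta)$ is finite.
\end{lem}

\begin{proof}
If $S=0$, this is Theorem \ref{thm:known}(3), so assume that $S\neq0$. If $F$ is a curve, then $F=\PP^1$ and $\Delta-S$ is supported in at most one point, so the group is finite cyclic.

Let $\dim F\geq2$. Outside a closed subset of codimension at least $3$, the klt pair $(F,\Delta-S)$ has quotient singularities, see for instance \cite{CGG24}. It thus defines a smooth orbifold $\mathcal F$. By the classification of plt surface pairs, we may assume that $S$ defines a smooth divisor $\cS\subseteq\mathcal F$. Then $\pi_1(F,\Delta)=\pi_1(\mathcal F\setminus\cS)$. Moreover $\pi_1(\cS)=\pi_1(S,\Delta_S)$, where $K_S+\Delta_S=(K_F+\Delta)|_S$. The pair $(S,\Delta_S)$ is klt, so $\pi_1(\cS)$ is finite by Theorem \ref{thm:known}(3).

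Cutting by general very ample divisors gives a compact orbifold surface $\Sigma\subseteq\mathcal F$, on which $\Sigma\cap\cS$ is a smooth ample curve. We apply the Lefschetz theorem for quasi-projective manifolds \cite[Part II, \S\S1.2 and 5.1]{GM88} to the complement of $\cS$ and of the orbifold locus. It shows, first, that $\pi_1(\Sigma\setminus\cS)$ surjects onto $\pi_1(\mathcal F\setminus\cS)$. It shows, second, that the fundamental group of a punctured tubular neighbourhood of $\Sigma\cap\cS$ in $\Sigma$ surjects onto $\pi_1(\Sigma\setminus\cS)$. Hence $\pi_1(\mathcal F\setminus\cS)$ is a quotient of $\pi_1(\mathcal N^\times)$, where $\mathcal N^\times$ is the complement of the zero section in the normal bundle $\mathcal N$ of $\cS$.

In the exact sequence
$$\pi_2(\cS)\to\Z\to\pi_1(\mathcal N^\times)\to\pi_1(\cS),$$
the first map is given by $c_1(\mathcal N)$. The bundle $\mathcal N$ has positive degree on $\Sigma\cap\cS$. So this map is non-zero, by the Hurewicz theorem on the universal cover of $\cS$, which is a finite cover. Thus $\pi_1(\mathcal N^\times)$ is finite.
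\end{proof}

\begin{lem}\label{lem:generation}
Let $Y\to S$ be a surjective morphism of projective manifolds with connected fibres. Let $G$ be a reduced simple normal crossing divisor on $Y$, and let $\Delta=\sum(1-1/k_D)D$ be a standard boundary supported on $G$, where $k_D=1$ is allowed. Assume that $K_Y+\Delta$ is not pseudoeffective on a general fibre.

Then there is a fibration $Y\dashrightarrow T$ over $S$, with $\dim T<\dim Y$, with the following property. For general $t\in T$ over $s\in S$, the image of the fundamental group of the fibre over $t$ in $\pi_1(Y_s\setminus G)$ has a subgroup of finite index generated by finitely many conjugates of elements $\mu_D^{k_D}$, where $D$ is a component of $G|_{Y_s}$ with $k_D<\infty$.
\end{lem}

\begin{proof}
Call a projective log smooth pair $(Y',\Delta')$ a \emph{model} if $Y'$ is birational to $Y$, and every prime divisor on $Y'$ either has coefficient $1$ in $\Delta'$, or is a divisor on $Y$ and has the same coefficient as in $\Delta$. Consider all models together with a morphism $Y'\to T$ over $S$ with connected fibres, such that $K_{Y'}+\Delta'$ is not pseudoeffective on a general fibre. Choose one for which the relative dimension $d\geq1$ is minimal.

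Run a $(K_{Y'}+\Delta')$-MMP with scaling over $T$. It ends with a $\Q$-factorial dlt pair $(Y'',\Delta'')$ and a Mori fibre space. A log resolution of this pair, with coefficient $1$ on the exceptional divisors, is again a model. So the Mori fibre space has relative dimension $d$, and we may assume that its base is $T$. Let $(F,\Delta_F)$ be a general fibre.

We claim that $\lfloor\Delta''\rfloor$ has at most one component dominating $T$. Suppose that $S_1$ and $S_2$ are two such components. Then $d\geq2$, since $-(K_F+\Delta_F)$ is ample. As the relative Picard number is one, there is a rational function $u$ whose divisor over the generic point of $T$ is $m_1S_1-m_2S_2$, with $m_1,m_2>0$. Let $F_1$ be the normalisation of a component of a general member of the pencil defined by $u|_F$. The base locus of this pencil is $S_1\cap S_2\cap F$. At its generic points the pair $(F,\Delta_F)$ is log smooth, and $du/u$ is a nowhere vanishing logarithmic form. Adjunction therefore gives
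$$(K_F+\Delta_F)|_{F_1}=K_{F_1}+\Delta_{F_1},$$
where $\Delta_{F_1}$ has coefficient $1$ over the base locus and is the restriction of $\Delta_F$ elsewhere. This class is anti-ample. Now take a log resolution of $(Y'',\Delta'')$ on which $u$ is a morphism, with coefficient $1$ on the exceptional divisors. The Stein factorisation of its map to $T\times\PP^1$ contradicts the minimality of $d$. The claim is proved.

The components of $\lfloor\Delta''\rfloor$ are normal. Hence $\lfloor\Delta_F\rfloor$, if it is not zero, is normal and ample. It is then irreducible, by connectedness if $d\geq2$ and for degree reasons if $d=1$. So $\pi_1(F,\Delta_F)$ is finite by Lemma \ref{lem:plt}.

Let $U$ be a small dense open subset common to $Y''$ and $Y\setminus G$. The kernel of $\pi_1(U\cap F)\to\pi_1(F,\Delta_F)$ is generated by the conjugates of the loops $\mu_D^{k_D}$, where $D$ runs through the divisors in $F\setminus U$ with coefficient $1-1/k_D<1$. Each such $D$ is cut out by a divisor on $Y$ with the same coefficient. If that divisor is not in $G$, then $\mu_D$ is trivial in $\pi_1(Y_s\setminus G)$. Finally, the kernel has finite index in a finitely generated group, so finitely many of these conjugates generate it.
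\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:fibres}]
\emph{Step 1.} We choose $\varepsilon$. The set
$$I=\Big\{1-\frac{1-c\rho}k\ \Big|\ k,\rho\in\Z,\ k\geq1,\ 0\leq\rho<1/c\Big\}$$
satisfies the DCC. Let $F$ be a Fano variety of dimension at most $b$. Let $\Xi$ be a divisor on $F$ with coefficients in $I$, and let $P$ be a reduced divisor with no component in common with $\Xi$. Assume that both are $\Q$-Cartier and numerically proportional to $K_F$. We claim that for a sufficiently small $\varepsilon=\varepsilon(b)$ the following holds:
\begin{equation}\label{eq:acc}
\begin{gathered}
\text{if $(F,\Xi+(1-\varepsilon)P)$ is klt and $-(K_F+\Xi+(1-\varepsilon)P)$ is ample,}\\
\text{then $(F,\Xi+P)$ is lc and $-(K_F+\Xi+P)$ is nef.}
\end{gathered}
\end{equation}
Log canonicity follows from the ACC for log canonical thresholds. If nefness failed for arbitrarily small $\varepsilon$, we would obtain lc pairs with $K_{F_i}+\Xi_i+t_iP_i\equiv0$ and $P_i\neq0$, where $t_i$ increases strictly to $1$. This contradicts Theorem \ref{thm:known}(2) for the DCC set $I\cup\{t_i\}$.

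\medskip
\emph{Step 2.} We construct a Mori fibre space with $\varepsilon$-lc fibres. A $(K_Y+\Theta)$-MMP ends with a klt pair $(Y_0,\Theta_0)$ and a Mori fibre space $Y_0\to Z_0$. There are finitely many divisors over $Y_0$ with log discrepancy less than $\varepsilon$ with respect to $(Y_0,0)$. Let $Y_1\to Y_0$ be a $\Q$-factorial extraction of exactly these divisors. Then $Y_1$ is $\varepsilon$-lc.

Choose a general ample $\Q$-divisor $A_0$ such that $(Y_0,\Theta_0+A_0)$ is klt and $K_{Y_0}+\Theta_0+A_0\sim_{\Q,Z_0}0$. Let $A_1$ be the pullback of $A_0$, and let $K_{Y_1}+\Theta_1$ be the pullback of $K_{Y_0}+\Theta_0$. The extracted divisors have coefficients greater than $1-\varepsilon$ in $\Theta_1$.

A $K_{Y_1}$-MMP over $Z_0$ ends with a Mori fibre space $Y'\to Z'$, where $Y'$ is $\varepsilon$-lc. This MMP is crepant for $(Y_1,\Theta_1+A_1)$, and $A_1$ is big. Hence, if $\Theta'$ is the pushforward of $\Theta_1$, then $(Y',\Theta')$ is klt and $-(K_{Y'}+\Theta')$ is ample over $Z'$. Every prime divisor on $Y'$ with coefficient at most $1-\varepsilon$ in $\Theta'$ is a divisor on $Y$, and has the same coefficient in $\Theta$. If this coefficient is zero, then $\chi(\mu_D)=1$. So $\chi$ is defined on the fundamental group of $Y'_{\rm reg}\setminus\Supp\Theta'$.

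Let $F$ be a general fibre of $Y'\to Z'$, and let $G$ be the support of $\Theta'|_F$. Let $\Xi$ be the part of $\Theta'|_F$ with coefficients at most $1-\varepsilon$, and let $P$ be the sum of the remaining components of $G$. Set
$$\Delta_0=\sum_{D\subseteq\Supp\Xi}(1-1/k_D)D\leq\Xi.$$
The divisors $\Xi$, $P$ and $\Delta_0$ are restrictions of divisors on $Y'$. They are therefore $\Q$-Cartier and numerically proportional to $K_F$. By \eqref{eq:acc}, the pair $(F,\Xi+P)$ is lc and $-(K_F+\Xi+P)$ is nef.

\medskip
\emph{Step 3.} Assume that $\Delta_0=\Xi$, and take $Z=Z'$. For all components $D$ of $\Xi$ we have $\rho_D=0$, hence $\chi(\mu_D)^{k_D}=1$. Thus a finite quotient of $H_0$ of order $m$ is a quotient of $\pi_1(F,\Delta_m)$, where
$$\Delta_m=\Delta_0+(1-1/m)P.$$
The pair $(F,\Delta_0)$ is klt and $-(K_F+\Delta_0)$ is ample. By convexity and Step 2, the same is true for $(F,\Delta_m)$. Theorem \ref{thm:known}(3) gives (i).

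\medskip
\emph{Step 4.} Assume that $\Delta_0\neq\Xi$. Then $\Xi-\Delta_0$ is ample. So $\Delta=\Delta_0+P$ is a standard boundary with $-(K_F+\Delta)$ ample, and its coefficients belong to a finite set depending only on $b$.

By Theorem \ref{thm:known}(1), a fixed multiple of $-K_F$ embeds $F$ with bounded degree in a projective space of bounded dimension. The non-zero coefficients of $\Theta'|_F$ are at least $c$, so $G$ has bounded degree as well. Group the components of $G$ according to their coefficients in $\Delta$. Then $(F,G,\Delta)$ defines a point of a product of Hilbert schemes, and this point lies in a subscheme of finite type depending only on $b$. Let $\mathcal H$ be the constructible subset of this subscheme on which $F$ is a normal variety, $G$ is a reduced divisor, and $K_F+\Delta$ has negative degree. The embedding is anticanonical, so it exists over the function field of $Z'$. Hence, over a dense open subset of $Z'$, our family is the pullback of the universal family by a morphism with image in $\mathcal H$.

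Let $S\subseteq\mathcal H$ be a smooth irreducible locally closed subset. Take a log resolution of a compactification of the universal family over $S$, and give the exceptional divisors coefficient $1$. The log canonical class is not pseudoeffective on a general fibre, so Lemma \ref{lem:generation} applies. After shrinking $S$, we obtain a dense open subset $U$ of the universal family and smooth topological fibre bundles
$$U\to T\to S$$
with connected fibres and $\dim T<\dim U$. We may also assume that the resolved family is log smooth over $S$, hence topologically locally trivial together with its boundary. Since $T$ is connected, the conclusion of Lemma \ref{lem:generation} then holds for \emph{every} $t\in T$, with the same index and the same number of generators.

By Noetherian induction, $\mathcal H$ is a finite union of such sets $S$. Choose $N$ larger than all the indices and numbers of generators which occur. A dense open subset $Z''\subseteq Z'$ maps to one of the sets $S$. The morphism
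$$U\times_SZ''\to Z:=T\times_SZ''$$
defines a fibration $Y\dashrightarrow Z$ with $\dim Z<\dim Y$. The components of $G$ with $k_D<\infty$ are those of $\Xi$, so $\chi$ maps the generators given by Lemma \ref{lem:generation} to distinguished elements. This proves (ii).
\end{proof}

\section{Bounding the dimension}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{general}]
After replacing $B$ by an open subset of a finite cover, we may assume that $B$ is smooth, that $\cA$ is polarised, and that $X\dashrightarrow B$ is a fibration. Let $V$ and $\Gamma$ be as in Remark \ref{rem:hodge}. For an admissible subspace $W$, let $\Gamma_W$ be the image of $\Gamma$ in $GL(W)$. Let $\varepsilon$ and $N$ be as in Proposition \ref{pro:fibres}, and set $R=1/c$. All bounds below depend only on $b$.

We consider pairs consisting of a fibration $B\dashrightarrow Y$ and an admissible subspace $W\subseteq V$, such that:
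\begin{enumerate}[(1)]
\item $\dim V/W\leq l$;
\item the monodromy group $Q\subseteq\Gamma_W$ of a general fibre of $B\dashrightarrow Y$ is finite and $l$-bounded.
\end{enumerate}
We start with $Y=B$, $W=V$ and $l=1$.

Given such a pair, we apply Lemma \ref{lem:clean}. After shrinking $W$ and replacing $l$ by a number depending only on $l$ and $b$, we may assume that on $W$ we have
\begin{equation}\label{eq:clean}
\rho(q)>\max\{26,(N+2)R\}\quad\text{for all }1\neq q\in Q.
\end{equation}
If the local monodromy of $W$ along every prime divisor of $X$ is trivial, we stop. Otherwise we construct a new pair with smaller $\dim Y$, where the new $l$ again depends only on $l$ and $b$.

To do so, apply Proposition \ref{pro:notpsef} to $X\dashrightarrow\cA_W$, and then apply Proposition \ref{pro:fibres}. We get a fibration $Y\dashrightarrow Z$ with $\dim Z<\dim Y$. Let $\Gamma_0\subseteq\Gamma_W$ be the monodromy group of a general fibre of $B\dashrightarrow Z$. It is a finitely generated normal subgroup containing $Q$, and $\Gamma_0/Q=H_0$.

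Suppose first that $H_0$ satisfies (i) of Proposition \ref{pro:fibres}. Let $\Gamma_1$ be the intersection of all subgroups of $\Gamma_0$ of index at most $N$; it has finite index. The commutator subgroup of $\Gamma_1$ is trivial in every finite quotient of $H_0$. The group $\Gamma_0$ preserves a lattice and $Q$ is finite, so $H_0$ is residually finite. Hence $[\Gamma_1,\Gamma_1]\subseteq Q$, and a torsion free subgroup of finite index in $\Gamma_1$ is abelian. By Remark \ref{rem:hodge}, applied on the fibre, $\Gamma_0$ is finite.

Now (i) applies to $H_0$ itself. The subgroup of $H_0$ generated by the $N!$-th powers is characteristic and abelian, and it has bounded rank and index. Its preimage in $\Gamma_0$ is normal in $\Gamma_W$. Therefore $(Z,W)$ satisfies (1) and (2), with a larger $l$.

Suppose next that $H_0$ satisfies (ii). Then there are $s_1,\dots,s_N\in\Gamma_0$ with $\rho(s_i)\leq R$ such that the subgroup
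$$\Gamma_2=Q\cdot\langle s_1,\dots,s_N\rangle$$
has index at most $N$ in $\Gamma_0$. The set
$$\Sigma=\{s\in\Gamma_0\mid\rho(s)\leq R\}$$
is invariant under conjugation by $\Gamma_W$, so its fixed space $W'\subseteq W$ is admissible. We claim that
$$\dim W/W'\leq2NR.$$
Indeed, let $s,s'\in\Sigma$ lie in the same left coset of $\Gamma_2$. Write $s=s'qv$ with $q\in Q$ and $v\in\langle s_1,\dots,s_N\rangle$. Since $v$ is trivial on the common fixed space of the $s_i$, we have $\rho(v)\leq NR$. Hence $\rho(q)\leq(N+2)R$, and $q=1$ by \eqref{eq:clean}. Thus $W'$ is the common fixed space of the $s_i$ and of at most one element of $\Sigma$ from each coset. This proves the claim.

The $s_i$ act trivially on $W'$. So the image of $\Gamma_0$ in $GL(W')$ contains the image of $Q$ with index at most $N$. Therefore $(Z,W')$ satisfies (1) and (2), with a larger $l$.

The process stops after at most $b$ steps. We obtain an admissible subspace $W\subseteq V$ whose codimension is at most a constant $2g(b)$, and which has trivial local monodromy along every prime divisor of $X$. The corresponding local system then extends to $X$. Its monodromy group is virtually abelian, hence finite by Remark \ref{rem:hodge}. Consequently, there is a finite \'etale cover $X'\to X$ on which the pullback of $\cA_W$ is constant, say with fibre $A$. As $X\dashrightarrow\cA_W$ is dominant, so is the induced map $X'\dashrightarrow A$. Thus
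$$g-g(b)\leq\tfrac12\dim W=\dim A\leq h^0(X',\Omega^1_{X'})\leq\tilde q(X).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After blowing up $X$ and shrinking $B$, we may assume that the fibration is a smooth projective morphism over $B$. Its relative Albanese variety is a torsor under an abelian scheme $\cA\to B$, and the relative Albanese map is birational. A multisection gives a finite surjective map from this torsor to $\cA$, over an open subset of $B$. Hence $X$ dominates $\cA$. The assumptions of Theorem \ref{general} hold for the original manifold $X$ by Lemma \ref{lem:S}, and $\tilde q(X)=0$. The theorem follows.
\end{proof}

\begin{rem}\label{rem:examples}
Let $C$ be the elliptic curve with an automorphism of order $6$ fixing the origin.

(1) The quotient of $C^5$ by the diagonal action of $\Z/6$ is rationally connected, see \cite{KL09}. Let $\Z/6$ act faithfully on $\PP^1$. Then $(C^5\times\PP^1)/(\Z/6)$ is birational to $C^5/(\Z/6)\times\PP^1$, and it is fibred over $\PP^1$ with general fibre $C^5$. Taking products shows that $g(b)\geq5b$. We do not know whether $g(b)$ can be chosen linear in $b$.

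(2) Smoothness cannot simply be dropped in Theorem \ref{main}(b). For every $g\equiv2\pmod3$, the quotient $C^{g+1}/(\Z/3)$ is simply connected, and it has canonical singularities and trivial canonical class. It is fibred over $\PP^1$ with general fibre $C^g$.
\end{rem}

\begin{thebibliography}{EFGMS25}

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BFMS22]{BFMS22} L.~Braun, S.~Filipazzi, J.~Moraga and R.~Svaldi, \emph{The Jordan property for local fundamental groups}, Geom. Topol. \textbf{26} (2022).

\bibitem[Bir21]{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[Bra21]{Bra21} L.~Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. \textbf{226} (2021).

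\bibitem[Cao13]{Cao13} J.~Cao, \emph{A remark on compact K\"ahler manifolds with nef anticanonical bundles and its applications}, arXiv:1305.4397.

\bibitem[CGG24]{CGG24} B.~Claudon, P.~Graf and H.~Guenancia, \emph{Equality in the Miyaoka--Yau inequality and uniformization of non-positively curved klt pairs}, C. R. Math. \textbf{362} (2024).

\bibitem[CH19]{CH19} J.~Cao and A.~H\"oring, \emph{A decomposition theorem for projective manifolds with nef anticanonical bundle}, J. Algebraic Geom. \textbf{28} (2019).

\bibitem[CP11]{CP11} F.~Campana and Th.~Peternell, \emph{Geometric stability of the cotangent bundle and the universal cover of a projective manifold}, Bull. Soc. Math. France \textbf{139} (2011).

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[dJS22]{dJS22} R.~de~Jong and F.~Shokrieh, \emph{Faltings height and N\'eron--Tate height of a theta divisor}, Compos. Math. \textbf{158} (2022).

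\bibitem[EFGMS25]{EFGMS} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri and R.~Svaldi, \emph{Boundedness of some fibered K-trivial varieties}, arXiv:2507.00973.

\bibitem[GM88]{GM88} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[HMX14]{HMX14} C.~D.~Hacon, J.~McKernan and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014).

\bibitem[KL09]{KL09} J.~Koll\'ar and M.~Larsen, \emph{Quotients of Calabi--Yau varieties}, Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. \textbf{270}, Birkh\"auser, 2009.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Ogu97]{Ogu97} K.~Oguiso, \emph{A note on moderate abelian fibrations}, Birational algebraic geometry, Contemp. Math. \textbf{207}, Amer. Math. Soc., 1997.

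\bibitem[P\u{a}u97]{Pau97} M.~P\u{a}un, \emph{Sur le groupe fondamental des vari\'et\'es k\"ahl\'eriennes compactes \`a classe de Ricci num\'eriquement effective}, C. R. Acad. Sci. Paris \textbf{324} (1997).

\bibitem[ZZ05]{ZZ05} Y.~Zhang and K.~Zuo, \emph{Calabi--Yau varieties with fibre structures}, arXiv:math/0504141.

\end{thebibliography}

\end{document}
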